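\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\ti}{\tilde}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent{\it Step #1)}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rIm}{Im}
\DeclareMathOperator{\rRe}{Re}

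\begin{document}
\begin{center}
{\Large\bf Pointwise decay for the magnetic Schr\"odinger\\[4pt]
equation with rough fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove the $L^1\to L^\infty$ decay $|t|^{-3/2}$ for the 3D magnetic
Schr\"odinger equation when zero is neither an eigenvalue nor a resonance.
The only other hypotheses are scale invariant size conditions on the magnetic
field $B$ and the scalar potential $V$. They hold if
$|B|+|V|\le C\jx^{-2-\ve}$, and we show that the condition on $B$ is sharp.
The weighted decay of Komech and Kopylova follows for the optimal range of
weights. The proof rests on an exact expansion of the magnetic resolvent over
broken rays.
\smallskip

\noindent{\em Keywords}: dispersive estimate, weighted decay, magnetic
Schr\"odinger equation, Kato class, Wiener algebra.
\smallskip

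\noindent{\em Mathematics Subject Classification}: 35Q41, 35B40, 35P25, 47A40
\end{abstract}

\section{Introduction}
This paper concerns the time decay of solutions to the equation
\begin{equation}\label{SE}
i\dot\psi=H\psi:=P^2\psi+V(x)\psi,\qquad P=-i\na-A(x),\quad x\in\R^3,
\end{equation}
with real potentials $A\in L^2_{\rm loc}$ and $V$. Let $B=\curl A$, and let
$d(x,\ell)$ be the distance from $x$ to a straight line $\ell$. We use the
global Kato norm and its analogue for lines,
\[
\|V\|_\cK=\sup_{y}\int\frac{|V(x)|}{|x-y|}\,dx,\qquad
\|B\|_\cL=\sup_{\ell}\int\frac{|B(x)|}{d(x,\ell)}\,dx .
\]
Both are invariant under the scaling $V\mapsto s^2V(sx)$,
$B\mapsto s^2B(sx)$. Denote by $\cK_0$ and $\cL_0$ the closures of
$C_0^\infty$ in these norms. We assume that
\begin{equation}\label{BV}
B\in\cL_0,\qquad V\in\cK_0 .
\end{equation}
No smoothness or smallness is required. For example, (\ref{BV}) holds if
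\begin{equation}\label{beta}
|B(x)|+|V(x)|\le C\jx^{-\beta},\quad\beta>2,\qquad \jx=(1+|x|^2)^{1/2},
\end{equation}
and $\cL_0$ also contains all compactly supported $L^p$ functions with $p>2$.
Our only spectral assumption is that zero is neither an eigenvalue nor a
resonance:
\begin{equation}\label{SC}
H\psi=0,\quad\psi\in L^6,\quad P\psi\in L^2\qquad\Longrightarrow\qquad\psi=0 .
\end{equation}
This is automatic for $V\ge0$, since then $P\psi=0$ and $|\psi|$ is constant.

The main result, Theorem \ref{main}, states that (\ref{BV}) and (\ref{SC})
imply
\begin{equation}\label{disp}
\|e^{-itH}\cP_c\|_{L^1\to L^\infty}\le C|t|^{-3/2},\qquad t\ne0,
\end{equation}
where $\cP_c$ projects onto the orthogonal complement of the eigenfunctions.
In the spaces $L^2_\sigma=\jx^{-\sigma}L^2$ this gives
\begin{equation}\label{wd}
\|e^{-itH}\cP_c\|_{L^2_\sigma\to L^2_{-\sigma}}\le C\langle t\rangle^{-3/2},
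\qquad\sigma>3/2 .
\end{equation}
The range of $\sigma$ is optimal even for the free equation. The norm of $\cL$
is also the right one: by Theorem \ref{sharp}, estimate (\ref{disp}) with $V=0$
holds for all fields dominated by a small multiple of a given function $M$
\emph{if and only if} $\|M\|_\cL<\infty$. In particular, (\ref{disp}) can fail
for $\beta=2$, for compactly supported $B\in L^2$, and for compactly supported
$A$ which is H\"older continuous of every order less than one.

We now compare this with earlier work. For $A=0$, weighted decay goes back to
Jensen and Kato \cite{JK}, and (\ref{disp}) to Journ\'e, Soffer and Sogge
\cite{JSS}. Rodnianski and Schlag \cite{RS} treated small $V\in\cK$. Beceanu
and Goldberg \cite{BG} treated all $V\in\cK_0$ without eigenvalues or
resonances in $[0,\infty)$. For $A\neq0$, Komech and Kopylova \cite{KK} proved
(\ref{wd}) for $\sigma>5/2$, assuming that $V$, $A$, $\na A$ decay faster than
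$|x|^{-3}$ and $\na^2A$ faster than $|x|^{-2}$. Their spectral condition
implies (\ref{SC}). Strichartz estimates for large $A$ are proved in
\cite{EGS}, and further decay estimates with weights in \cite{CCV,DW}.

The closest result is due to Beceanu and Kwon \cite{BK}, who obtained
(\ref{disp}) for large magnetic potentials. They require four derivatives of
$A$, two derivatives of $V$, and roughly inverse square decay of $A$ itself.
They also need zero to be regular for both $H=-\Delta+U$ and $-\Delta-U$.
Their potentials satisfy (\ref{BV}), because
$\|B\|_\cL\le C\|\na^2A\|_{L^1}$ by an $L^1$ Hardy inequality which appears in
their paper. We remove the extra derivatives, the extra decay and the
condition on $-\Delta-U$. Even for $A=0$ we remove the assumption of \cite{BG}
on positive energies. We do not decide whether positive eigenvalues can occur
under (\ref{BV}); we show that they are finite in number and do not affect
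(\ref{disp}). The case where (\ref{SC}) fails is not treated.

It remains to describe the method. Each term of the Born series for $A\ne0$
loses one more power of the frequency. We replace this series by an exact
expansion over broken rays (Theorem \ref{rays}). In it, $A$ enters through a
phase of modulus one and through a factor at each corner, which is linear in
$B$ and independent of the frequency. We have not found this expansion in the
literature. Its first term is the usual parametrix of gauge invariant
perturbation theory \cite{N}, and its proof uses the Cauchy--Riemann operator
on the sphere familiar from \cite{NP}. An elementary inequality (Lemma
\ref{geo}) then bounds all terms by powers of $\|B\|_\cL$.

The reduction of (\ref{disp}) to Wiener algebra bounds, and the local
inversion in that algebra, follow \cite{RS,BG,BK}. At positive energies we
adapt Agmon's argument \cite{A} and the virial method \cite{FH,AHK}. Our
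counterexample uses the oscillating potentials of Goldberg and Visan
\cite{GV}.

\section{Free equation}
We write the spectral parameter as $\lam^2$, with $\lam$ in the open upper
half-plane $\C_+$. The resolvents of $-\Delta$, $H_A=P^2$ and $H$ are denoted
by $R_0(\lam)$, $R_A(\lam)$ and $R(\lam)$, and the same letters stand for
their kernels. Thus
\[
R_0(\lam;x,y)=e^{i\lam|x-y|}/(4\pi|x-y|).
\]
By $\|\cdot\|$ we denote the $L^2$ norm, and by $\cH^s$ the Sobolev spaces.

\begin{defin}
For $F$ holomorphic in an open set $D\subset\C_+$, let $[F]=[F]_D$ be the least
$c\le\infty$ such that
\[
\Big|\int F(k+i\ve)\vp(k)\,dk\Big|\le
c\,\sup_{\rho\in\R}\Big|\int e^{ik\rho}\vp(k)\,dk\Big|
\]
for all $\ve>0$ and $\vp\in C_0^\infty(\R)$ with $\supp\vp+i\ve\subset D$.
For vector functions we add the norms of the components.
\end{defin}
By the Hahn--Banach and Riesz theorems, $[F]\le c$ means that on each
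horizontal section of $D$ the function $F$ is the Fourier transform of a
measure of mass at most $c$. Hence $[\,\cdot\,]$ is a Banach algebra norm,
$\sup|F|\le[F]$, and $[e^{ir\lam}]\le1$ for $r\ge0$. The norm does not
increase when $D$ shrinks. Countably many pairs $(\ve,\vp)$ suffice in the
definition, so the norm is measurable in parameters and satisfies Minkowski's
integral inequality. We will use the domains
\[
D_\Lam=\{\lam\in\C_+:|\lam|>\Lam\},\qquad
D(k,\delta)=(k-\delta,k+\delta)+i(0,\delta),\quad k\in\R .
\]

\begin{lemma}\label{wien}
i) $[1/\lam]_{D_\Lam}\le C/\Lam$.\\
ii) Let $D=D(k,\delta)$. Then $[\lam-k]_D\le C\delta$. If $[F']_D<\infty$, then
the limit $F(k)$ exists and $[F-F(k)]_D\le C\delta[F']_D$.
\end{lemma}
\begin{proof}
By scaling, let $\Lam=\delta=1$. For $\rIm\lam\ge1/2$ use
$1/\lam=-i\int_0^\infty e^{i\lam\rho}d\rho$. On the other sections of $D_1$
the function $1/\lam$ has extensions bounded in $\cH^1(\R)$, and so does
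$\lam-k$ on the sections of $D$. Finally,
$F(\lam)-F(k)=(\lam-k)\int_0^1F'(k+s(\lam-k))\,ds$, and the dilation does not
increase the norm.
\end{proof}

Set $N_r(F)=r[F]+[F']$. The Leibniz rule gives
\begin{equation}\label{prod}
N_r(F_0F_1)\le(r_0^{-1}+r_1^{-1})N_{r_0}(F_0)N_{r_1}(F_1),\qquad r\le r_0+r_1 .
\end{equation}
For kernels $K(\lam;x,y)$ define
$\|K\|_D=\sup_{x\ne y}N_{|x-y|}(K(\cdot\,;x,y))$. Then
$\|R_0\|_{\C_+}\le1/(2\pi)$, and (\ref{prod}) implies
\begin{equation}\label{KVK}
\|K_1VK_2\|_D\le2\|V\|_\cK\|K_1\|_D\|K_2\|_D .
\end{equation}
If $\|K\|_D<\infty$, then for $f,h\in C_0^\infty$ the function
$F(\lam)=\langle K(\lam)f,h\rangle$ satisfies
\begin{equation}\label{goal}
[F]_D<\infty,\qquad [F']_D\le C\|f\|_{L^1}\|h\|_{L^1},
\end{equation}
with $C$ independent of $f,h$. Bounds of this form yield time decay.

\begin{lemma}\label{stone}
Let $\mu$ be a complex measure on $\R$. Suppose that
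$F(\lam)=\int(E-\lam^2)^{-1}d\mu(E)$ extends holomorphically to a strip
$D=\R+i(0,\ve_0)$, and that $[F]_D+[F']_D<\infty$. Then $\mu$ is absolutely
continuous on $[0,\infty)$, and with an absolute constant $C$,
\[
\Big|\int_{[0,\infty)}e^{-itE}d\mu(E)\Big|\le C[F']_D\,|t|^{-3/2}.
\]
\end{lemma}
\begin{proof}
The function $F$ is bounded and continuous up to $\R$. So $\mu(\{0\})=0$, and
the density of $\mu$ at $E=k^2$, $k>0$, is $(F(k)-F(-k))/2\pi i$. Take an even
$\chi\in C_0^\infty(\R)$ with $\chi(0)=1$. The integral is the limit, as
$\ve\to0$ and then $n\to\infty$, of
\[
\frac1{\pi i}\int e^{-itk^2}\chi(k/n)F(k+i\ve)\,k\,dk
=-\frac1{2\pi t}\int e^{-itk^2}\partial_k\big(\chi(k/n)F(k+i\ve)\big)dk .
\]
We have $|\int e^{-itk^2+ik\rho}\chi(k/n)\,dk|\le C|t|^{-1/2}$, and the same
holds for $\chi'$. So the right side is at most $C|t|^{-3/2}([F']+[F]/n)$.
\end{proof}

For $H=-\Delta$ this gives (\ref{disp}) and (\ref{wd}). The latter fails for
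$\sigma=3/2$. Indeed, for large $t$ the function
$f=\jx^{-3}1_{2|x|\le\sqrt t}$ satisfies $\|f\|^2_{L^2_{3/2}}\le C\log t$ and
$|\langle e^{it\Delta}f,f\rangle|\ge ct^{-3/2}\log^2t$.

\section{Perturbed equation}
\subsection{The potentials}
Clearly $\|\cdot\|_\cK\le\|\cdot\|_\cL$. Moreover, uniformly in $\ell$,
\begin{equation}\label{hol}
\|1/d(\cdot,\ell)\|_{L^q(|x|<r)}\le C_q\,r^{3/q-1},\qquad1\le q<2 .
\end{equation}
By H\"older's inequality and summation over dyadic shells, this justifies the
examples given after (\ref{BV}). Denote $Ib=|x|^{-2}*|b|$.

\begin{lemma}\label{riesz}
For all lines $\ell$ and points $y$,
\[
\int_\ell Ib\,ds\le\pi\|b\|_\cL,\qquad
\int\frac{Ib(x)}{|x-y|^2}\,dx\le C\|b\|_\cK,\qquad
\|(Ib)^2\|_\cK\le C\|b\|_\cK^2 .
\]
\end{lemma}
\begin{proof}
The first two bounds follow from $\int_\ell|x-z|^{-2}ds(x)=\pi/d(z,\ell)$ and
$|x|^{-2}*|x|^{-2}=C|x|^{-1}$. By symmetry in $z,z'$,
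\[
(Ib(x))^2\le18\iint\frac{|b(z)||b(z')|\,dz\,dz'}{|x-z|^2(|x-z|+|z-z'|)^2}.
\]
As a function of $x$, the kernel is radial about $z$ and has integral
$4\pi/|z-z'|$. By Newton's theorem its integral against $|x-y|^{-1}$ is at most
$4\pi/(|z-z'||z-y|)$. Now integrate in $z'$ and then in $z$.
\end{proof}

The Schur test for $|V|^{1/2}(-\Delta)^{-1}|V|^{1/2}$ and the diamagnetic
inequality give
\begin{equation}\label{form}
\int|V||u|^2dx\le\frac{\|V\|_\cK}{4\pi}\,\|\na|u|\|^2
\le\frac{\|V\|_\cK}{4\pi}\min(\|\na u\|,\|Pu\|)^2 .
\end{equation}
We define $H$ by the form $\|Pu\|^2+\langle Vu,u\rangle$ on
$\{u\in L^2:Pu\in L^2\}$. By (\ref{form}), every $V\in\cK_0$ is relatively form
compact. So $H$ is bounded below and its negative spectrum is discrete.

Two potentials in $L^2_{\rm loc}$ with the same curl give operators conjugate
by a function of modulus one \cite{L}. Thus (\ref{SC}) and (\ref{disp}) are
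gauge invariant. Unless stated otherwise we use the Coulomb gauge
\[
A=A_B:=\curl(-\Delta)^{-1}B,\qquad|A_B|\le IB/(4\pi),\qquad\dv A_B=0 .
\]
Here $\curl A_B=B$, because the divergence of the bounded field
$(-\Delta)^{-1}B$ is harmonic, and hence zero. By Lemma \ref{riesz} and
(\ref{form}),
\begin{equation}\label{Au}
\|A_Bu\|\le C\|B\|_\cK\|\na|u|\|,
\end{equation}
so the form domain is $\cH^1$.

\begin{lemma}\label{appr}
Let $B\in\cL$ and $\dv B=0$. There are real $a_j\in C_0^\infty$ such that
$a_j\to A_B$ in $L^2_{\rm loc}$ and $\|\curl a_j\|_\cL\le C\|B\|_\cL$. If
$B\in\cL_0$, then also $\curl a_j\to B$ in $\cL$.
\end{lemma}
\begin{proof}
Let $\chi_j=\chi(x/j)$, where $\chi\in C_0^\infty(|x|<2)$ equals one on the
unit ball. Let $a_j$ be the mollification of $\chi_jA_B$ at the scale $1/j$.
Mollification and multiplication by $\chi_j$ are uniformly bounded on $\cL$,
and tend strongly to the identity on $\cL_0$. It remains to estimate
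$\na\chi_j\times A_B$. We claim that
\[
j^{-1}\|1_{j\le|x|\le2j}\,Ib\|_\cL\le C\|b\|_\cL .
\]
Indeed, the part of $Ib(x)$ coming from $|x-z|\le j$ has $\cL$ norm at most
$4\pi j\|b\|_\cL$, by Minkowski's inequality. The rest is pointwise at most
$\|b\|_\cK/j$, and we apply (\ref{hol}) with $q=1$. For $b\in C_0^\infty$ the
left side is $O(1/j)$. Hence it tends to zero for all $b\in\cL_0$.
\end{proof}

\subsection{Expansion over broken rays}
Set $e_{xy}=(x-y)/|x-y|$ and
\[
\phi(x,y)=\int_0^1A(y+s(x-y))\cdot(x-y)\,ds,\qquad
G_0(\lam;x,y)=e^{i\phi(x,y)}R_0(\lam;x,y).
\]
For later use we recall the Poincar\'e gauge formula for smooth $A$:
\begin{equation}\label{poin}
A^y(x):=A(x)-\na_x\phi(x,y)=\int_0^1sB(y+s(x-y))\times(x-y)\,ds .
\end{equation}
For distinct unit vectors $\om,\nu$ define
\[
\Gamma(\om,\nu)=\frac{\nu-\om+i\,\nu\times\om}{1-\om\cdot\nu},\qquad
|\Gamma(\om,\nu)|\le\frac3{|\om-\nu|}.
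\]
The dot product is always bilinear. Consider the broken ray with vertices
$y=z_0,z_1,\dots,z_{n+1}=x$ and directions $e_j=e_{z_{j+1}z_j}$, and put
\[
G_n(\lam;x,y)=\int\prod_{j=0}^nG_0(\lam;z_{j+1},z_j)
\prod_{j=1}^nB(z_j)\cdot\Gamma(e_j,e_{j-1})\;dz_1\dots dz_n .
\]
The following identity is proved in Appendix \ref{appA}.

\begin{theorem}\label{rays}
Let $A$ be smooth and bounded with all its derivatives. If $\rIm\lam$ is large
enough, then for $f\in C_0^\infty$
\[
R_A(\lam)f=\sum_{n=0}^\infty G_n(\lam)f\quad\text{in }L^2 .
\]
\end{theorem}

The next lemma allows us to remove the corners one at a time.

\begin{lemma}\label{geo}
Let $x\ne y$, $r_0=|z-y|$, $r_1=|x-z|$, $e_0=e_{zy}$, $e_1=e_{xz}$ and
$\om\in S^2$. Let $\ell$ be the line through $x$ and $y$, and $\ell'$ the line
through $x$ with direction $\om$. Then for $z\notin\ell\cup\ell'$
\begin{equation}\label{geo1}
\Big(\frac1{r_0}+\frac1{r_1}\Big)\frac{|\om-e_{xy}|}{|\om-e_1|\,|e_1-e_0|}
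\le\frac1{d(z,\ell)}+\frac2{d(z,\ell')}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\rho=r_0+r_1$. The point $p=(r_1y+r_0x)/\rho$ lies on $\ell$, and
\begin{equation}\label{zp}
z-p=r_0r_1(e_0-e_1)/\rho .
\end{equation}
Hence $d(z,\ell)\le r_0r_1|e_0-e_1|/\rho$. Since $x-r_1\om\in\ell'$, we also
have $d(z,\ell')\le r_1|\om-e_1|$. Further, $|x-y-\rho e_1|=r_0|e_0-e_1|$.
This implies $\rho-|x-y|\le r_0|e_0-e_1|$, and therefore
$\rho|e_{xy}-e_1|\le2r_0|e_0-e_1|$. Inserting
$|\om-e_{xy}|\le|\om-e_1|+|e_1-e_{xy}|$ in the left side of (\ref{geo1}), we
obtain the two terms on the right.
\end{proof}

Let $X_D$ be the Banach space of measurable $\C^4$-valued functions
$g(\lam;x,\om,y)$, holomorphic in $\lam\in D$, with the norm
\[
\|g\|_{X_D}=\sup_{x\ne y,\ \om\ne e_{xy}}
|\om-e_{xy}|\,N_{|x-y|}\big(g(\cdot\,;x,\om,y)\big).
\]
Put $\gamma=(\Gamma,1)\in\C^4$ and $g_0=\gamma(\om,e_{xy})G_0(\lam;x,y)$.
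Then $\|g_0\|_{X_D}\le C$. For a $\C^4$-valued $b\in\cL$ define
\[
T_bg(\lam;x,\om,y)=\int\gamma(\om,e_{xz})\,G_0(\lam;x,z)\;
b(z)\cdot g(\lam;z,e_{xz},y)\,dz .
\]
Inequalities (\ref{prod}) and (\ref{geo1}) give the key bound
\begin{equation}\label{Tb}
\|T_b\|_{X_D\to X_D}\le C\|b\|_\cL
\end{equation}
with an absolute constant. By Lemma \ref{riesz}, replacing $B$ by $\ti B$
changes $\phi$ by at most $\|B-\ti B\|_\cL/4$. So $g_0$ and $T_b$ depend
continuously in norm on $B\in\cL$ and $b\in\cL$, uniformly in $D$.

The fourth components of $g_0$ and $T_bg$ do not depend on $\om$. Taking
$\om=-e_{xy}$, we see that their norms $\|\cdot\|_D$ are bounded by the norms
in $X_D$. With $T=T_{(B,0)}$ and $v\in C_0^\infty$ we have
\begin{equation}\label{chain}
G_n=(T^ng_0)_4,\qquad G_mvG_n=(T^mT_{(0,v)}T^ng_0)_4,
\end{equation}
and similarly for longer products.

\begin{lemma}\label{sum}
Let (\ref{BV}) hold, let $D$ be $\C_+$ or $D_\Lam$, and let $\|T^3\|<1$ in
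$X_D$.\\
i) The series $\sum G_n$ converges in $\|\cdot\|_D$ to the kernel of $R_A$.\\
ii) If $\sum(-R_AV)^nR_A$ converges in $\|\cdot\|_D$, and $H-\lam^2$ is
invertible for $\lam\in D$, then the sum is the kernel of $R$.
\end{lemma}
\begin{proof}
i) Convergence follows from (\ref{Tb}) and (\ref{chain}). Take
$B_j=\curl a_j$ from Lemma \ref{appr}. By continuity the series for $B_j$
converges for large $j$, and its sum tends to the sum for $B$. The potential
$A_{B_j}$ is smooth with bounded derivatives. So Theorem \ref{rays} and
analytic continuation identify the sum for $B_j$ with the resolvent in $D$.
These resolvents converge to $R_A$, by (\ref{Au}) applied to $B_j-B$.

ii) For $\lam=i\kappa$ with large $\kappa$, the Born series converges to
$R(\lam)$ in the sense of forms. Its terms have the stated kernels, as one sees
by approximating $V$ in $\cK$ by test functions. Now continue analytically.
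\end{proof}

Together with (\ref{Tb}), (\ref{KVK}) and (\ref{form}), this proves the
following.

\begin{cor}\label{small}
There is an absolute $\eta>0$ with the following property. If (\ref{BV}) holds
and $\|B\|_\cL+\|V\|_\cK\le\eta$, then $H\ge-\Delta/2$ and
$\|R\|_{\C_+}\le1$.
\end{cor}

\subsection{Limiting absorption principle and zero point}
Assume (\ref{BV}). By Lemma \ref{appr} we can choose real $a,v\in C_0^\infty$
such that $B_1=B-\curl a$ and $V_1=V-v$ satisfy
$\|B_1\|_\cL+\|V_1\|_\cK\le\eta$. We decrease the absolute constant $\eta$
when necessary. Let $A_1=A_{B_1}$ and $H_1=(-i\na-A_1)^2+V_1$. By Corollary
\ref{small}, the resolvent $R_1$ of $H_1$ satisfies
\begin{equation}\label{R1}
[R_1(\cdot\,;x,y)]_{\C_+}\le|x-y|^{-1},\qquad[R_1'(\cdot\,;x,y)]_{\C_+}\le1 .
\end{equation}
In this subsection we use the gauge $A=A_1+a$. It differs from $A_B$ by a
smooth gradient, which does not affect (\ref{goal}). Then
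\[
H=H_1+W,\qquad W=2ia\cdot\na+i\dv a+2a\cdot A_1+|a|^2+v .
\]
The operator $W$ is symmetric, has compactly supported coefficients, and maps
$\cH^1$ to $L^2$ by (\ref{Au}). We will use, for both $H$ and $H_1$, the
localization identity
\begin{equation}\label{ims}
\langle H\chi u,\chi u\rangle=\rRe\langle Hu,\chi^2u\rangle+\|u\na\chi\|^2,
\qquad\chi\in C_0^\infty\text{ real}.
\end{equation}
The next theorem is proved in Appendix \ref{appB}, using only (\ref{R1}) and
the preceding lemmas.

\begin{theorem}\label{eig}
Let (\ref{BV}) hold and $k>0$. Then $\ker(H-k^2)$ is finite dimensional, and
its elements are $O(\jx^{-N})$ for every $N$.
\end{theorem}

Now assume (\ref{SC}) and fix $k\in\R$. Let $Q$ be the orthogonal projection
onto $\ker(H-k^2)$, so that $Q=0$ for $k=0$. Put $\ti W=W+Q$ and
$\ti H=H+Q=H_1+\ti W$. Then $k^2$ is not an eigenvalue of $\ti H$. Let
$\ti R$ be the resolvent of $\ti H$.

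\begin{pro}\label{low}
There is $\delta>0$ such that for all $f,h\in C_0^\infty$ the function
$F(\lam)=\langle\ti R(\lam)f,h\rangle$ extends holomorphically to
$D=D(k,\delta)$ and satisfies (\ref{goal}).
\end{pro}
\begin{proof}
{\it Step i)} Put $S(\lam)=\ti WR_1(\lam)$ and $Y=L^1(\jx^{-4}dx)\supset L^2$.
We show that $S(i)$ extends to a compact operator $Y\to L^1$. Write
$H_1=-\Delta+W_1$, where $W_1=2iA_1\cdot\na+|A_1|^2+V_1$. The kernel of
$W_1R_0(i)$ is bounded by
\[
Ce^{-|x-y|/2}\Big(\frac{|A_1(x)|}{|x-y|^2}
+\frac{|A_1(x)|^2+|V_1(x)|}{|x-y|}\Big).
\]
By Lemma \ref{riesz} this operator has norm $O(\eta)$ in $Y$. It also has norm
$O(\eta)$ in $\cH^{-1}$, by (\ref{form}) and (\ref{Au}). Hence
$S(i)=\ti WR_0(i)\sum(-W_1R_0(i))^n$, with convergence in both spaces. The map
\[
y\mapsto\langle y\rangle^4\,\ti WR_0(i;\cdot,y)\in L^1
\]
is continuous and vanishes at infinity. Here we use $A_1\in L^2_{\rm loc}$,
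the continuity of translations, and Theorem \ref{eig}. So its range is
precompact, and $\ti WR_0(i):Y\to L^1$ is compact.

A compact operator on an $L^1$ space has a kernel, by the Dunford--Pettis
theorem. Thus $S(i)$ has a kernel $s$ with
$\int|s(x,y)|\,dx\le C\langle y\rangle^{-4}$.

\step{ii} Consider the Banach algebra of kernels with the norm
\[
|K|_D=\operatorname*{ess\,sup}_y\int[K(\cdot\,;x,y)]_D\,dx,
\]
and adjoin the identity. For kernels independent of $\lam$ this is the
operator norm in $L^1$. The resolvent identity gives
\[
S(\lam)=S(i)+(\lam^2+1)S(i)R_1(\lam).
\]
By Step i) and (\ref{R1}), $S(\lam)$ is compact in $L^1$, and
$|S|_D+|S'|_D\le C$ for $\delta\le1$. By Lemma \ref{wien}, the compact limit
$S(k)$ exists and
\begin{equation}\label{Sk}
|S-S(k)|_D\le C\delta .
\end{equation}

\step{iii} We show that $1+S(k)$ is invertible in $L^1$. For
$\vp\in L^2_2\subset L^1$ put $u_\lam=R_1(\lam)\vp$. By (\ref{R1}), the
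function $\lam\mapsto u_\lam\in L^\infty$ is bounded and Lipschitz, with
constants $O(\|\vp\|_{L^2_2})$. Apply (\ref{ims}) for $H_1$ to
$u_\lam-u_{\lam'}$, noting that
$H_1(u_\lam-u_{\lam'})=\lam^2u_\lam-\lam'^2u_{\lam'}$. We see that for bounded
$\lam$ the same is true with values in $\cH^1_{\rm loc}$. So $u_\lam$ has a
limit $u$ as $\lam\to k$, and $S(\lam)\to S(k)$ in the operator norm of
$L^2_2$. Each $S(\lam)$ is compact in $L^2_2$, since the embedding
$L^2_2\subset\cH^{-1}$ is compact. Hence so is $S(k)$.

Suppose that $\vp+S(k)\vp=0$. Then $\vp=-\ti Wu$ and $\ti Hu=k^2u$. If $k=0$,
then
\[
\|\na u_{i\ve}\|^2\le2\langle\vp,u_{i\ve}\rangle\le C .
\]
So $u\in L^6$ and $Pu\in L^2$, and $u=0$ by (\ref{SC}). If $k\ne0$, note that
$\langle u,\vp\rangle=-\langle u,\ti Wu\rangle$ is real. By (\ref{R1}), for
$\lam=k+i\ve$,
\[
2|k|\ve\|u_\lam\|^2=|\rIm\langle u_\lam,\vp\rangle|
=|\rIm\langle u_\lam-u,\vp\rangle|\le\ve\|\vp\|_{L^1}^2 .
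\]
Thus $u_\lam$ is bounded in $L^2$, and then in $\cH^1$ by the equation. So
$u\in\cH^1$, and $u=0$ because $k^2$ is not an eigenvalue of $\ti H$.

In both cases $\vp=0$. By the Fredholm theorem, $1+S(k)$ maps $L^2_2$ onto
itself. So it has dense range in $L^1$. Being Fredholm of index zero, it is
invertible in $L^1$.

\step{iv} By (\ref{Sk}) and the Neumann series, $1+S$ is invertible in our
algebra for small $\delta$. Thus $f_\lam=(1+S(\lam))^{-1}f$ satisfies
$\int[f_\lam(x)]_D\,dx\le C\|f\|_{L^1}$. The same holds for $h_\lam$ in
$D(-k,\delta)$. For $\rRe\lam\ne0$ the function
$f-\ti W\ti R(\lam)f\in L^2_2$ solves the equation defining $f_\lam$. Hence
$\ti R(\lam)f=R_1(\lam)f_\lam$, and
\[
F(\lam)=\langle R_1(\lam)f_\lam,h\rangle,\qquad
F'(\lam)=2\lam\langle\ti R(\lam)f,\ti R(-\bar\lam)h\rangle
=\langle R_1'(\lam)f_\lam,h_{-\bar\lam}\rangle .
\]
The reflection $F(\lam)\mapsto\overline{F(-\bar\lam)}$ preserves the norms
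$[\,\cdot\,]$. Therefore (\ref{goal}) follows from (\ref{R1}).
\end{proof}

\subsection{High energy decay}
\begin{lemma}\label{three}
Let $B,b_1,b_2,b_3\in\cL_0$. Then the norm of $T_{b_3}T_{b_2}T_{b_1}$ in
$X_{D_\Lam}$ tends to zero as $\Lam\to\infty$.
\end{lemma}
\begin{proof}
{\it Step i)} By continuity and Lemma \ref{appr}, we may assume that $\phi$ is
smooth and that $b_j\in C_0^\infty(\Omega)$ for a ball $\Omega$. Since
$T_{b_3}$ uses its argument only over $\Omega$, it suffices to treat
$T_2T_1$, where $T_j=1_\Omega(x)T_{b_j}$.

Take a smooth $\zeta$ with $\zeta(s)=0$ for $s\le1$ and $\zeta(s)=1$ for
$s\ge2$. Define $T_j^\delta$ by inserting the factor
$\zeta(|x-z|/\delta)\,\zeta(|\om-e_{xz}|/\delta)$ into the integral. For
$x\in\Omega$ this factor differs from one on a set of $z\in\Omega$ of measure
$O(\delta^2)$. By (\ref{geo1}) and (\ref{hol}) with $q=3/2$, we get
$\|T_j-T_j^\delta\|\le C\delta^{2/3}$, uniformly in $\Lam$. So it suffices to
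treat $T_2^\delta T_1^\delta$ for fixed $\delta$.

\step{ii} Write the intermediate vertex as $z'=z+r\nu$, $\nu\in S^2$. The
argument of $g$ does not depend on $r$, so for $x\in\Omega$
\[
T_2^\delta T_1^\delta g=\int_\Omega\int_{S^2}m(\lam)\;
b_1(z)\cdot g(\lam;z,\nu,y)\,d\nu\,dz,\qquad
m(\lam)=\int_0^\infty e^{i\lam\rho(r)}\alpha(r)\,dr .
\]
Here $\rho(r)=r+|x-z'|$. The amplitude $\alpha$ is smooth in $r$, and is
bounded with its derivative uniformly in $x,z,\om,\nu$. On its support
$\delta\le r\le\operatorname{diam}\Omega$, $|x-z'|\ge\delta$, and
\[
\rho'(r)=1-\nu\cdot e_{xz'}=|\nu-e_{xz'}|^2/2\ge\delta^2/2 .
\]
One integration by parts and Lemma \ref{wien} give $[m]+[m']\le C/\Lam$. Since
$|x-y|\le|z-y|+C$, we obtain
\[
N_{|x-y|}(T_2^\delta T_1^\delta g)\le\frac C\Lam\,\|g\|_{X_{D_\Lam}}
\int_\Omega\int_{S^2}\frac{1+|z-y|^{-1}}{|\nu-e_{zy}|}\,d\nu\,dz
\le\frac C\Lam\,\|g\|_{X_{D_\Lam}}.\qedhere
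\]
\end{proof}

\begin{theorem}\label{high}
Let (\ref{BV}) hold. Then $\|R\|_{D_\Lam}<\infty$ for large $\Lam$.
\end{theorem}
\begin{proof}
By Lemmas \ref{three} and \ref{sum}, $\|R_A\|_{D_\Lam}$ is bounded for large
$\Lam$, and
\[
\|R_A-G_0-G_1-G_2\|_{D_\Lam}\to0,\qquad\Lam\to\infty .
\]
We claim that $K=(R_AV)^3R_A$ satisfies $\|K\|_{D_\Lam}\to0$. By (\ref{KVK}) we
may replace $V$ by $v\in C_0^\infty$, and $R_A$ by $G_0+G_1+G_2$. By
(\ref{chain}), each of the resulting terms is the fourth component of a product
of at least three operators $T_b$ applied to $g_0$. So Lemma \ref{three} proves
the claim. Since $(R_AV)^4=KV$, the Born series converges in
$\|\cdot\|_{D_\Lam}$ for large $\Lam$ by (\ref{KVK}). Now apply Lemma
\ref{sum} ii).
\end{proof}

\section{Time decay}
\begin{theorem}\label{main}
Let conditions (\ref{BV}) and (\ref{SC}) hold. Then $H$ has finitely many
eigenvalues, counted with multiplicity, and no singular continuous spectrum.
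Moreover, estimates (\ref{disp}) and (\ref{wd}) hold.
\end{theorem}
\begin{proof}
An eigenvalue produces a pole of some matrix element of the resolvent. By
Proposition \ref{low}, the eigenvalues of $H$ do not accumulate at any point
$k^2\ge0$. By Theorem \ref{high} they are bounded above. The negative spectrum
is discrete and bounded below. With Theorem \ref{eig}, this shows that the
total multiplicity is finite.

Let $E_j$ be the positive eigenvalues and $Q_j$ their projections. For
$f,h\in C_0^\infty$ put
\[
F(\lam)=\langle R(\lam)f,h\rangle
-\sum_j\frac{\langle Q_jf,h\rangle}{E_j-\lam^2}.
\]
This function corresponds to the spectral measure of the pair $f,h$ with its
positive atoms removed. It differs from the function of Proposition \ref{low}
by finitely many terms $\pm\langle Q_jf,h\rangle/(E-\lam^2)$ with $E\ne k^2$.
By Theorem \ref{eig}, $|\langle Q_jf,h\rangle|\le C\|f\|_{L^1}\|h\|_{L^1}$.
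Expanding these terms in powers of $\lam-k$ and using Lemma \ref{wien}, we see
that $F$ satisfies (\ref{goal}) in $D(k,\delta)$ for some $\delta=\delta(k)>0$.
In the same way, Theorem \ref{high} and expansion in powers of $1/\lam$ give
(\ref{goal}) in $D_\Lam$ for large $\Lam$.

Cover $[-\Lam,\Lam]$ by finitely many intervals $(k-\delta(k),k+\delta(k))$,
and add the set $\{|k|>\Lam\}$. The functions of a subordinate smooth partition
of unity are constant near infinity, so they are Fourier transforms of finite
measures. Hence (\ref{goal}) holds in a strip $\R+i(0,\ve_0)$ independent of
$f,h$. Lemma \ref{stone} now excludes singular continuous spectrum and gives
\[
|\langle e^{-itH}\cP_cf,h\rangle|\le C|t|^{-3/2}\|f\|_{L^1}\|h\|_{L^1}.
\]
This is (\ref{disp}). Estimate (\ref{wd}) follows from unitarity and the
embeddings $L^2_\sigma\subset L^1$, $L^\infty\subset L^2_{-\sigma}$ for
$\sigma>3/2$.
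\end{proof}

\section{Sharpness of the condition on the field}
\begin{theorem}\label{sharp}
Let $V=0$, and let $M\ge0$ be lower semicontinuous and locally integrable.\\
i) If $\|M\|_\cL<\infty$, then there is $\ve>0$ such that (\ref{disp}) holds,
with $\cP_c=1$, whenever $|B|\le\ve M$.\\
ii) If $\|M\|_\cL=\infty$, then there is a potential $A$ with
\[
|B|+|\na A|\le M,\qquad|A|\le e^{-|x|},\qquad
A\in\bigcap_{\alpha<1}C^\alpha,\qquad A=0\ \text{on}\ \{M=0\},
\]
such that (\ref{SC}) holds and $\cP_c=1$, but (\ref{disp}) fails.
\end{theorem}

Part ii) applies to $M=\ve\jx^{-2}$. It also applies to the $L^2$ function
equal to $1/(d|\log d|)$ in the cylinder $\{0<d<1/2,\ |x_1|<1\}$ and to zero
elsewhere, where $d$ is the distance to the $x_1$-axis. These are the examples
announced in the Introduction. The proof uses the following lemma.

\begin{lemma}\label{lens}
Let $A_0\in C_0^\infty$, let $\ell$ be a line, and let
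$0\le b\in C_0^\infty(\R^3\setminus\ell)$. For every small $t>0$ there is a
real $a\in C_0^\infty$, supported in $\supp b$, such that $|a|\le Ct$,
$|\na a|\le b+Ct$, and
\[
t^{3/2}\|e^{-itH_{A_0+a}}\|_{L^1\to L^\infty}\ge
c_0\int\frac{b(z)}{d(z,\ell)}\,dz .
\]
Here $C$ is independent of $t$, and $c_0>0$ is an absolute constant.
\end{lemma}
\begin{proof}
{\it Step i)} We may assume $b\not\equiv0$. We use the notation of Lemma
\ref{geo} and its proof. Let $x,y\in\ell$ go to infinity in opposite
directions. On $\supp b$ the vectors $e_0,e_1$ tend to the direction of $\ell$,
and $z-p$ is orthogonal to $e_0+e_1$ by (\ref{zp}). So we can fix $x,y$, and
then $\mu>0$, such that on $\supp b$
\[
|e_0+e_1|\ge1,\qquad|z-p|\le2d(z,\ell),\qquad\mu\rho^2\le1 .
\]
Let $\phi$ be the phase of $A_0$, and define
\[
\Theta=\frac{\rho^2}{4t}+\phi(z,y)-\phi(z,x),\qquad
a=\frac{t\,b}{\rho|e_0-e_1|}\,\frac{e_0+e_1}{|e_0+e_1|}\cos\Theta .
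\]
Since $\na\rho=e_0-e_1$, both $a$ and $-a$ satisfy the required pointwise
bounds.

\step{ii} Let $K_\tau(r)=(4\pi\tau)^{-3/2}e^{-r^2/4\tau}$ and
$\kappa=\mu t^2$. Put
\[
u(s)=e^{i\phi(z,y)}K_{\kappa+is}(r_0),\qquad
w(s)=e^{i\phi(z,x)}K_{\kappa+i(s-t)}(r_1).
\]
Then $\|u(0)\|_{L^1}=\|w(t)\|_{L^1}=1$. The $L^2$ norms of $u,w$ are
$O(t^{-3/2})$, and those of their gradients are $O(t^{-5/2})$.

The potential $A_0^y(z)$ of (\ref{poin}) is orthogonal to $z-y$. It is bounded
with its derivatives, since $\phi(z,y)$ is homogeneous of degree zero in $z-y$
for large $z$. Hence
\[
(i\partial_s-H_{A_0})u=-(i\dv A_0^y+|A_0^y|^2)u,
\]
and similarly for $w$. With $P_0=-i\na-A_0$, let
\[
H_\pm=H_{A_0\pm a}=H_{A_0}\mp(a\cdot P_0+P_0\cdot a)+|a|^2 .
\]
The residuals $q_u=(i\partial_s-H_\pm)u$ and $q_w=(i\partial_s-H_\pm)w$ are
$O(t^{-3/2})$ in $L^2$. So $\psi(s)=e^{-isH_\pm}u(0)$ satisfies
$\|\psi(s)-u(s)\|=O(t^{-1/2})$ for $0\le s\le t$. Integrating
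$\partial_s\langle\psi,w\rangle=i\langle\psi,q_w\rangle$, we obtain
\begin{equation}\label{Z}
\langle e^{-itH_\pm}u(0),w(t)\rangle=Z_0\pm iZ+O(t^{-1}),\qquad
Z=\int a\cdot J\,dz,
\end{equation}
where $J=\int_0^t(\bar w\,P_0u+u\,\overline{P_0w})\,ds$, and $Z_0$ does not
depend on the sign.

\step{iii} For $\rRe\tau>0$ we have
\[
\int_0^\tau K_\sigma(r_0)K_{\tau-\sigma}(r_1)\,d\sigma
=\frac{\rho}{4\pi r_0r_1}K_\tau(\rho).
\]
For $\tau>0$ this follows by the Laplace transform, which takes $K_\tau(r)$ to
$e^{-r\sqrt\xi}/4\pi r$. For complex $\tau$ it follows by analyticity.

Take $\tau=2\kappa+it$ and the path $0\to\kappa\to\kappa+it\to\tau$. On
$\supp b$ the two horizontal segments contribute $O(t^\infty)$, also after
differentiation in $r_0,r_1$. Moreover,
\[
K_\tau(\rho)=(4\pi it)^{-3/2}e^{i\rho^2/4t-\mu\rho^2/2}(1+O(t)).
\]
In $J$, the product of the two Gaussians is acted on by the operator
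$-i(e_0\partial_{r_0}+e_1\partial_{r_1})-A_0^y-A_0^x$. Hence, on $\supp b$,
\[
J=c_1t^{-5/2}\frac{\rho^2}{r_0r_1}e^{-\mu\rho^2/2}e^{i\Theta}(e_0+e_1)
+O(t^{-3/2})
\]
with an absolute constant $c_1\ne0$. By (\ref{zp}),
\[
Z=c_1t^{-3/2}\int\frac{b\,|e_0+e_1|}{|z-p|}\,e^{-\mu\rho^2/2}\,
\frac{1+e^{2i\Theta}}2\,dz+O(t^{-1/2}).
\]
The integral containing $e^{2i\Theta}$ tends to zero, since $\na\rho\ne0$ on
$\supp b$. Thus $t^{3/2}|Z|\ge2c_0\int b/d(z,\ell)\,dz$ for small $t$. For one
of the signs in (\ref{Z}) we have $|Z_0\pm iZ|\ge|Z|$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
i) Take $a_j$ from Lemma \ref{appr}. For small $\ve$, Corollary \ref{small} and
Lemma \ref{stone} give $\|e^{-itH_{a_j}}\|_{L^1\to L^\infty}\le C|t|^{-3/2}$
uniformly in $j$. Convergence of magnetic potentials in $L^2_{\rm loc}$ implies
strong resolvent convergence \cite{S}. So the estimate passes to the limit.

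ii) Since $M$ is lower semicontinuous, there are lines $\ell_j$ and functions
$b_j\in C_0^\infty(\{M>0\}\setminus\ell_j)$ with
\[
0\le b_j\le4^{-j}M/2,\qquad c_0\int\frac{b_j(z)}{d(z,\ell_j)}\,dz>j .
\]
Apply Lemma \ref{lens} successively with $b=b_j$ and
$A_0=a_1+\dots+a_{j-1}$. We obtain $a_j$, $t_j$, and test functions $f_j,h_j$
of unit $L^1$ norm such that
\begin{equation}\label{bad}
|\langle e^{-it_jH_A}f_j,h_j\rangle|>j\,t_j^{-3/2}
\end{equation}
for $A=a_1+\dots+a_j$. By resolvent convergence, (\ref{bad}) persists if $A$ is
changed by at most some $\ve_j>0$ in $L^\infty$. At each stage we take $t_j$ so
small that
\[
|\na a_j|\le4^{-j}M,\qquad\|a_j\|_{C^{1-1/j}}\le2^{-j},\qquad
|a_j|\le2^{-j}\min(e^{-|x|},\ve_1,\dots,\ve_{j-1}).
\]
Then $A=\sum a_j$ has the stated size and regularity, and satisfies
(\ref{bad}) for all $j$. Since $V=0$, we have $H\ge0$ and (\ref{SC}). Finally,
$H_A$ has no positive eigenvalues if $|A|\le C\jx^{-s}$ with $s>1$; see
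\cite{KT} or \cite[Theorem 3.1]{LSV}. Hence $\cP_c=1$.
\end{proof}

\appendix
\section{Proof of Theorem \ref{rays}}\label{appA}
We lift the equation $(P^2-\lam^2)u=f$ to a transport equation on
$\R^3\times S^2$. Let $\na_\om$, $\dv_\om$ and $\Delta_\om$ be the gradient,
divergence and Laplacian on $S^2$. For $p\in\C^3$ put
\[
\Pi p=\Pi_\om p=p-(\om\cdot p)\om+i\,\om\times p,\qquad
\cD=\Pi\na_\om=\na_\om+i\,\om\times\na_\om .
\]
Then $\dv_\om\cD=\Delta_\om$, and
\begin{equation}\label{Pi}
\Pi(\om\times p)=\om\times\Pi p=-i\Pi p,\qquad\cD(\om\cdot p)=\Pi p,\qquad
\int\cD w\,d\om=2\int\om w\,d\om .
\end{equation}

\begin{lemma}\label{dbar}
The operator $J_pw(\om)=\int p\cdot\Gamma(\om,\nu)w(\nu)\,d\nu$ is bounded in
every $\cH^s(S^2)$, and
\[
\cD J_pw=-4\pi w\,\Pi p,\qquad
\int J_pw\,d\om=4\pi\int(\om\cdot p)w\,d\om .
\]
\end{lemma}
\begin{proof}
The function $E=\log(1-\om\cdot\nu)$ satisfies
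$\Delta_\om E=4\pi\delta_\nu-1$. A direct computation gives
$p\cdot\Gamma(\om,\nu)=p\cdot\nu+\na_\nu E\cdot\Pi_\nu p$. Integrating by
parts, we find
\[
J_pw=\int(\nu\cdot p)w\,d\nu-4\pi\Delta_\om^{-1}\dv_\om(w\,\Pi p),
\]
where $\Delta_\om^{-1}$ acts on functions of mean zero. This proves the
boundedness and the second identity. It also shows that the tangent field
$Y=\cD J_pw+4\pi w\,\Pi p$ is divergence free. By (\ref{Pi}),
$\om\times Y=-iY$, so $Y$ is curl free as well. There are no nonzero harmonic
fields on $S^2$, so $Y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rays}]
{\it Step i)} Let $L=\om\cdot P-\lam$. Integration along rays gives
\[
L^{-2}g(x,\om)=-\int_0^\infty re^{i\lam r+i\phi(x,x-r\om)}g(x-r\om,\om)\,dr .
\]
The shift, combined with the factor $e^{i\phi}$, has polynomially growing norm
in $\cH^3(\R^3\times S^2)$. So the norm of $L^{-2}$ in this space tends to zero
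as $\rIm\lam\to\infty$. For large $\rIm\lam$, the equation
\[
w=-(4\pi)^{-1}L^{-2}\big(f+J_{B(x)}w\big)
\]
is therefore solved in $\cH^3$ by the iteration series $w=\sum w_n$. Passing
from polar to Cartesian coordinates, we see that $\int w_n\,d\om=G_nf$. Thus
$u=\int w\,d\om=\sum G_nf$ belongs to $\cH^3(\R^3)$. By Lemma \ref{dbar},
\begin{equation}\label{tr}
\cD L^2w=w\,\Pi B,\qquad\int(L^2+\om\cdot B)w\,d\om=-f .
\end{equation}

\step{ii} We claim that $q=\cD Lw+\Pi Pw$ vanishes. The relations
$[P_j,P_l]=i\epsilon_{jlm}B_m$ give $[L,P]=-i\,\om\times B$. By (\ref{Pi}),
\[
[L,\Pi P]=-\Pi B,\qquad\cD L=L\cD+\Pi P .
\]
Together with (\ref{tr}), this gives
\[
Lq=\cD L^2w-\Pi PLw+L\Pi Pw=w\,\Pi B-w\,\Pi B=0 .
\]
Since $q\in\cH^1$, $\om\cdot P$ is symmetric and $\rIm\lam>0$, we get $q=0$.

\step{iii} The same commutation relations give
$P\cdot\Pi P=P^2-(\om\cdot P)^2+\om\cdot B$. Also
$2(\om\cdot P)L-(\om\cdot P)^2=L^2-\lam^2$. Hence, by (\ref{Pi}) and
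(\ref{tr}),
\begin{align*}
0=P\cdot\int q\,d\om&=\int\big(2(\om\cdot P)L+P\cdot\Pi P\big)w\,d\om\\
&=\int(P^2-\lam^2+L^2+\om\cdot B)w\,d\om=(P^2-\lam^2)u-f .
\end{align*}
Thus $u=R_A(\lam)f$.
\end{proof}

\section{Proof of Theorem \ref{eig}}\label{appB}
Let $Hu=k^2u$. All constants below are independent of $u$. We apply the virial
identity to a smoothed version of $u$.

\step{i} We begin with two local bounds. In the gauge $A_1+a$, for real
$\chi\in C_0^\infty$ and $\lam\in\C_+$, we have $\chi u=R_1(\lam)f$ with
\[
f=(k^2-\lam^2)\chi u-2i\na\chi\cdot Pu-(\Delta\chi)u-W\chi u .
\]
By (\ref{ims}), the local $L^2$ norms of $Pu$ are bounded by those of $u$ on
slightly larger sets. Take $\lam=i$ and $\chi$ adapted to a unit ball. Then
(\ref{R1}) gives
\begin{equation}\label{B1}
U(x):=\operatorname*{ess\,sup}_{|y-x|<1}|u(y)|\le C\|u\|_{L^2(|y-x|<2)} .
\end{equation}
Next take $\lam=k+i/r$ with $r$ large, and $\chi$ adapted to the shell
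$r\le|x|\le2r$. Then $W\chi u=0$ and
$\|f\|\le Cr^{-1}\|u\|_{L^2(r/2<|x|<4r)}$. For $0\le b\in\cK$, the Schur test
and (\ref{R1}) give
\[
\|b^{1/2}R_1(\lam)\|^2
=\|b^{1/2}\rIm R_1(\lam)\,b^{1/2}\|/\rIm\lam^2\le Cr\|b\|_\cK .
\]
Consequently,
\begin{equation}\label{B2}
\int_{r\le|x|\le2r}b|u|^2dx\le\frac Cr\,\|b1_{|x|\ge r}\|_\cK
\int_{r/2<|x|<4r}|u|^2dx .
\end{equation}

Let $m(x)$ and $\kappa(x)$ be the $L^1$ and $\cK$ norms of $|B|+|V|$ restricted
to the ball of radius $2$ about $x$. Then $m\le2\kappa$, and $\kappa$ is
bounded and tends to zero at infinity. Fix $N$ and put
$w=\jx^{2N}\langle\ve x\rangle^{-2N}$, $0<\ve<1$. This weight is bounded and
radially increasing. Uniformly in $\ve$, its derivatives of order $j$ are
$O(\jx^{-j}w)$. Use (\ref{B1}), and then (\ref{B2}) with $b=m*1_{|x|<2}$ on
dyadic shells. Since $\|b1_{|x|\ge r}\|_\cK\to0$ by (\ref{BV}), we obtain
\begin{equation}\label{B3}
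\mathcal E:=\int\big(\jx^{-2}+\kappa^2+\jx m\big)wU^2dx
\le\int\alpha(x)\,w|u|^2dx ,
\end{equation}
where $\alpha$ is bounded, tends to zero at infinity, and is independent of
$\ve$ and $u$.

\step{ii} Return to the Coulomb gauge. Let $A^\flat$ be the convolution of $A$
with a nonnegative radial mollifier supported in the unit ball. Let $B^\flat$,
$P^\flat$ and $\phi$ be its field, momentum and phase. Then
$|B^\flat|+|\na B^\flat|\le Cm(x)$ in the unit ball about $x$. The remainder
$A^\sharp=A-A^\flat$ is divergence free. By Newton's theorem,
$|A^\sharp|\le I(B1_{|\cdot-x|<2})$ in that ball.

The function $u_x(y)=e^{i\phi(x,y)}u(y)$ solves the eigenvalue equation with
the potential $A'=(A^\flat)^x+A^\sharp$, in the notation of (\ref{poin}). That
is,
\begin{equation}\label{B4}
(-\Delta-k^2)u_x=-2i\dv(A'u_x)+V'u_x,\qquad V'=i\dv A'-|A'|^2-V .
\end{equation}
Restrict $A'$ and $V'$ to the unit ball about $x$. By (\ref{poin}), Lemma
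\ref{riesz}, and the bound $\int(Ib)^2dx\le C\|b\|_{L^1}\|b\|_\cK$, we have
\begin{equation}\label{B5}
\|A'\|_{L^1}+\|V'\|_{L^1}\le Cm(x),\qquad
\|IA'\|_{L^\infty}+\|V'\|_\cK\le C\kappa(x).
\end{equation}

Let $\theta(y)=\chi(y)\cos(k|y|)/(4\pi|y|)$, where
$\chi\in C_0^\infty(|y|<1/2)$ equals one near zero. Then
$(-\Delta-k^2)\theta=\delta-\zeta$ with $\zeta\in C_0^\infty(|y|<1/2)$. Define
\[
\ti u(x)=(\zeta*u_x)(x)=\int\zeta(x-y)e^{i\phi(x,y)}u(y)\,dy .
\]
Convolving (\ref{B4}) with $\theta$ and using (\ref{B5}), we get
$|u_x-\zeta*u_x|\le C\kappa(x)U(x)$ almost everywhere near $x$. Hence, at the
Lebesgue points of $u$,
\begin{equation}\label{B6}
|u-\ti u|\le C\kappa U .
\end{equation}
Under the integral defining $\ti u$, the operator $P^\flat$ acts on
$\zeta(x-y)$ as $-i\na_x-(A^\flat)^y(x)$. The last potential and its
derivatives are $O(m(x))$. So $F=((P^\flat)^2-k^2)\ti u$ equals
$\zeta*(-\Delta-k^2)u_x$ evaluated at $x$, up to $O(mU)$. By (\ref{B4}) and
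(\ref{B5}),
\begin{equation}\label{B7}
|\ti u|+|P^\flat\ti u|\le CU,\qquad|F|\le CmU .
\end{equation}

\step{iii} Let $X=wx$ and
$\mathcal A=(X\cdot P^\flat+P^\flat\cdot X)/2$. Computing
$\langle i[(P^\flat)^2,\mathcal A]\ti u,\ti u\rangle$ in two ways, we obtain
the virial identity
\begin{multline*}
2\int\partial_jX_l\,\rRe\big(P^\flat_j\ti u\,\overline{P^\flat_l\ti u}\big)dx
-\frac12\int(\Delta\dv X)|\ti u|^2dx\\
=O\Big(\int|X||B^\flat||\ti u||P^\flat\ti u|\,dx
+\int|F||\mathcal A\ti u|\,dx\Big).
\end{multline*}
It is justified by cutting off $X$ at infinity, since $w$ is bounded and
$U\in L^2$. As $w$ is radially increasing, the matrix $(\partial_jX_l)$ is at
least $w$ times the identity. So (\ref{B7}) gives
$\int w|P^\flat\ti u|^2dx\le C\mathcal E$. Next,
\[
k^2\int w|\ti u|^2dx=\int w|P^\flat\ti u|^2dx
-\frac12\int(\Delta w)|\ti u|^2dx-\rRe\langle F,w\ti u\rangle\le C\mathcal E .
\]
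By (\ref{B6}) and (\ref{B3}),
\[
\int w|u|^2dx\le C\mathcal E\le C\int\alpha w|u|^2dx .
\]
Outside a fixed ball $C\alpha\le1/2$, and this part is absorbed by the left
side. Letting $\ve\to0$, we get $\|u\|_{L^2_N}\le C_N\|u\|$. Pointwise decay
follows from (\ref{B1}). The unit ball of the eigenspace is bounded in
$\cH^1\cap L^2_1$, and hence compact in $L^2$. So the eigenspace is finite
dimensional. \qed

\end{document}
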